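# p-adic regulators of Rankin–Eisenstein classes at primes of bad reduction

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $f,g$ be newforms of weights $k+2,\ k'+2\ge2$, and let $0\le j\le\min(k,k')$. Kings, Loeffler and Zerbes [KLZ1, Theorems 6.5.9, 7.2.6] computed the $p$-adic regulator of the Rankin–Eisenstein class of $(f,g,j)$ at good ordinary primes, and deduced cases of Perrin-Riou's conjecture. The weight two case is due to Bertolini–Darmon–Rotger [BDR].

**Previous results.** The strongest extensions I know are the reciprocity laws for pairs of Hida families [KLZ2] and pairs of Coleman families [LZ], [Lo]. They reach ramified twists and some levels divisible by $p$, but require *both* forms to have finite slope up to twist. Benois–Horte [BH] treat extra zeros at good primes. For supercuspidal forms there are results about other classes: diagonal classes [Ma], and theta classes in the critical range [BS].

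**New results.** In everything below, $p$ is any prime and $g$ has arbitrary level and type at $p$. In particular, $g$ may be supercuspidal.

* **Theorem A** is the regulator formula at arbitrary level, for $f$ of finite slope. When $p\nmid N_f$, critical slope and repeated Hecke roots are allowed.
* **Theorem B** constructs a $p$-adic $L$-function when $f$ has slope $<(k+1)/2$, with no condition on $k-k'$. It proves Perrin-Riou's formula at the characters $x^s\chi(x)$, for $1\le s\le k+1$ and $\chi$ of any $p$-power conductor. These values characterise the function, even when $k\le k'$ and none of them is critical.
* **Corollary C** proves that the regulator is non-zero for almost all twists when $f$ is ordinary and $k\ge k'+2$.

The slope bound holds for all ordinary forms and for Steinberg forms of every weight. For example, Theorem B applies to two elliptic curves, the first ordinary or multiplicative at $p$ and the second additive.

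I do not treat two supercuspidal forms, nor the degenerate cases excluded by hypothesis (H) below. As in [KLZ1], nothing is claimed about the dimension of motivic cohomology.

**Method.** We realise the class in relative cohomology. This idea comes from Sangiovanni Vincentelli–Skinner, as developed at good primes by Huang–Kazi–Marannino [HKM]. We then restrict to an Igusa curve, using Hyodo–Kato theory for dagger spaces. No semistable model is needed. The use of $p$-depletion follows [BDR] and [KLZ1]. One input, Shao's comparison theorem [Sh], is cited from a preprint.

## 2. Set-up and statements

Fix embeddings of $\overline{\mathbf Q}$ in $\mathbf C$ and $\mathbf C_p$, and a large finite coefficient field $L/\mathbf Q_p$. Let $N_f,N_g$ be the levels and $\varepsilon_f,\varepsilon_g$ the characters. Let $M=Np^n$ be a multiple of both levels, with $p\nmid N$, $N\ge5$ and $n\ge1$. Put
$$r=k+k'-2j,\qquad m=k'-j,\qquad \theta=q\,d/dq,$$
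and regard $\varepsilon=\varepsilon_f\varepsilon_g$ as a character modulo $M$. A star denotes conjugation of Fourier coefficients.

### 2.1. The Igusa curve

Let $Y/\mathbf Q$ classify pairs $(E,\mu_M\hookrightarrow E)$. The same moduli problem gives a smooth affine model $\mathcal Y/\mathbf Z_p$, whose special fibre is the geometrically irreducible Igusa curve. Let $Z\subset Y^{\rm an}$ be the dagger generic fibre of the weak completion of $\mathcal Y$.

Write $\mathcal V_w=\operatorname{Sym}^wH^1(E/Y)$ in every realisation. At the cusp $\infty$, the bundle $\mathcal V_1$ has a basis $\omega,u$, where $\omega$ is the canonical differential and
$$\nabla\omega=u\,dq/q,\qquad\nabla u=0.$$
We choose the sign of the polarisation so that $\langle\omega,u\rangle=1$. Sections on $Z$ are determined by their Laurent expansions at $\infty$. A form $h$ of weight $w+2$ gives $\omega_h=h\,\omega^w\,dq/q$.

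Dividing by the canonical subgroup lifts Frobenius to $Z$ and to the universal curve over it. Let $\varphi$ be the induced map on the de Rham complex of $\mathcal V_w$. Put $V=p^{-w-1}\varphi$, and let $U$ be the left inverse of $V$ defined by the trace. Both commute with $\nabla$, and
$$U\Big(\sum_l a_l\,\omega^{w-l}u^l\,\tfrac{dq}q\Big)=\sum_l p^l\,U_p(a_l)\,\omega^{w-l}u^l\,\tfrac{dq}q .\tag{1}$$
On modular forms they are the usual $U_p$ and $q\mapsto q^p$. A section is *depleted* if $U$ kills it, that is, if only exponents prime to $p$ occur in its expansion.

The space $H^1(Z,\mathcal V_w)$ is finite-dimensional, so $U=V^{-1}$ on it. Also $H^0(Z,\mathcal V_w)=0$ for $w>0$. Indeed, a non-zero horizontal section would give a $p$-adic form of weight $-w$ with constant expansion, contrary to the irreducibility of the Igusa tower.

### 2.2. The class and its logarithm

Let $\mathbb V_f\subset H^1_{\text{ét}}(Y_{\overline{\mathbf Q}},\mathcal V_k)\otimes L$ be the summand on which $T_\ell=a_\ell(f)$ for $\ell\nmid M$. Define $\mathbb V_{g^*}$ similarly, and put
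$$\mathbf A=\mathbb V_f(-m),\qquad \mathbf B=\mathbb V_{g^*}(-r-1).$$
Normalise the Clebsch–Gordan map $\mathcal V_{k'}\otimes\mathcal V_r\to\mathcal V_k(-m)$ by
$$[x^{k'},y^r]=\langle x,y\rangle^m x^{j}y^{k-j}.$$

Transport Beilinson's motivic Eisenstein classes [KLZ1, 4.1.1, 4.3.3] by the Atkin–Lehner isomorphism $Y\cong Y_1(M)$, take the $\varepsilon$-component, and rescale. This gives a class with de Rham realisation $\omega_F$, where
$$F=\text{const}+\sum_{d,d'\ge1}\varepsilon(d)d^{r+1}q^{dd'}.$$
Since $p\mid M$, we have $UF=F$. Cup product with the étale realisation gives a Galois-equivariant morphism
$$\mathbf B[-2]\to R\Gamma_c(\mathcal V_{k'})\otimes R\Gamma(\mathcal V_r)\to R\Gamma(\mathcal V_k)(-m)\to\mathbf A[-1],\tag{2}$$
and hence a class $z\in H^1(\mathbf Q,\operatorname{Hom}(\mathbf B,\mathbf A))$.

By the projection formula, Poincaré duality in the second factor of $Y^2$ turns diagonal pushforward of a class into cup product with that class. Thus $z$ is the $(f,g)$-component of the class $\mathrm{Eis}^{[k,k',j]}_{1,M}$ of [KLZ1, 5.3.1], up to a non-zero rational normalising factor.

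We assume:

> **(H)** If $k=k'=j$, then $g^*\ne f$, and the local representations of $f$ and $g^*$ at $p$ are not isomorphic special representations.

For a de Rham representation $\mathbf X$, put $\mathbf X_{\rm dR}=D_{\rm dR}(\mathbf X)\otimes_L\mathbf C_p$. The Weil group $\mathcal W$ of $\mathbf Q_p$ acts linearly on this space, through $D_{\rm pst}$.

By local–global compatibility [Sa], the Frobenius weights of $\mathbb V_f$ are $k+1$, or $k$ and $k+2$ in the special case. The motivic weights of $\mathbf B$ and $\mathbf A$ differ by $r+2$. A common $\mathcal W$-constituent therefore forces $r=0$ and both forms to be special of the same type. So under (H),
$$\mathbf A_{\rm dR}\text{ and }\mathbf B_{\rm dR}\text{ have no common }\mathcal W\text{-constituent.}\tag{3}$$

Let $0\to\mathbf A\to\mathbf E\to\mathbf B\to0$ represent $z$ at $p$. We show in §3 that $\mathbf E$ is de Rham. By (3), $\mathbf E_{\rm dR}\to\mathbf B_{\rm dR}$ has a unique $\mathcal W$-equivariant section $t_{\mathcal W}$. Choose a filtered section $t_{\rm Fil}$ and put
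$$\log z=t_{\rm Fil}-t_{\mathcal W}\pmod{\operatorname{Fil}^0}.$$
This is the usual extension of the Bloch–Kato logarithm from $H^1_e$ to $H^1_g$. These two groups coincide here unless the Euler factor of $f\otimes g$ at $p$ has a pole at $1+j$.

Let $h$ be a $g^*$-isotypic cusp form of level $M$, and $\eta$ a functional on $\mathbf A_{\rm dR}$. Put
$$\langle\log z,\eta\otimes\omega_h\rangle=\eta\big((\log z)(\omega_h\otimes\omega_F)\big).$$
This is well defined, because $\omega_h\otimes\omega_F\in\operatorname{Fil}^{k'+r+2}$ and $\operatorname{Fil}^{k'+r+2}\mathbf A_{\rm dR}=0$.

### 2.3. The Rankin–Selberg kernel

Let $\sigma(x)=x^s\chi(x)$ be a character of $\mathbf Z_p^\times$, with $\chi$ of finite order and $s\in\{1,\dots,k+1\}$. Call $s$ *critical* if $s\ge k'+2$. Otherwise call it *geometric*, and write $s=1+j$. Put
$$\mathcal E_\sigma=\sum_{p\nmid dd'}\varepsilon(d)\,d^{k+1}d'^{\,-k'-2}\,\sigma(d'/d)\,q^{dd'},\qquad \gamma_l(s)=l!\binom{k+1-s}{l}\binom{s-k'-2}{l},$$
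$$\Xi(h,\sigma)=h\sum_{l=0}^k\gamma_l(s)\,\theta^{-l}\mathcal E_\sigma\;\omega^{k-l}u^l\,\tfrac{dq}q .$$
The leading coefficient $h\mathcal E_\sigma$ is the kernel used to define Hida's $p$-adic $L$-function.

**Lemma 1.** (a) A depleted one-form on $Z$ with values in $\mathcal V_w$ has a unique depleted primitive.

(b) $\Xi(h,\sigma)$ is the expansion of a section of $\mathcal V_k\otimes\Omega^1$ on $Z$.

*Proof.* (a) The form is exact, since $U$ is bijective on $H^1$. Apply $1-VU$ to any primitive. Uniqueness holds because horizontal sections have constant expansions.

(b) Suppose $s$ is geometric. Then $\mathcal G=\theta^{m+1}\mathcal E_\sigma$ is a classical depleted Eisenstein series of weight $r+2$. Solving $\nabla\xi=\omega_{\mathcal G}$ recursively gives its depleted primitive:
$$\xi=\sum_{i=0}^r(-1)^i\frac{r!}{(r-i)!}\,\theta^{-1-i}\mathcal G\;\omega^{r-i}u^i.$$
We have $[\omega^{k'},\omega^{r-i}u^i]=\binom im\binom rm^{-1}\omega^{k+m-i}u^{i-m}$. Putting $i=m+l$ gives
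$$[\omega_h,\xi]=(-1)^m m!\;\Xi(h,\sigma).\tag{4}$$

Suppose $s$ is critical, and put $e=\min(k+1-s,\ s-k'-2)$. Then $\mathcal G=\theta^{-e}\mathcal E_\sigma$ is a classical Eisenstein series of weight $k-k'-2e\ge1$. Expanding $\nabla^e\mathcal G$ shows that $\Xi(h,\sigma)$ is the algebraic section attached to the nearly holomorphic form $h\,\delta^e\mathcal G$. Here $\delta$ is the Maass–Shimura operator.

In both cases $\mathcal G$ has character $\varepsilon$ and level $Np^{2a}$, for any $a\ge n$ such that $\chi$ is defined modulo $p^a$. So the section lives on a higher Igusa curve and has character $\varepsilon_f$. That curve is a Galois cover of $Z$ through the diamond operators, so the section descends. ∎

### 2.4. The regulator formula

An *eigenfunctional* for $f$ with eigenvalue $\alpha$ is a linear form $\lambda$ on $H^1(Z,\mathcal V_k)$ such that:

* it has the eigenvalues of $f$ for the diamond operators and for $T_\ell$, $\ell\nmid M$;
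* $\lambda U=\alpha\lambda$;
* its composite $\eta_\lambda$ with restriction from $H^1_{\rm dR}(Y,\mathcal V_k)$ is non-zero.

Then $\alpha\neq0$, and $\eta_\lambda$ is a functional on $\mathbf A_{\rm dR}$.

If $p\nmid N_f$, every Frobenius eigenvector in the de Rham realisation of $f$ gives an eigenfunctional, by [KLZ1, 6.4.1] and the trace from $Z$. At any level, Coleman [Co] proves that $H\mapsto\omega_H$ identifies the parts of $U$-slope $<k+1$ of $M_{k+2}(\Gamma_1(M))$ and $H^1(Z,\mathcal V_k)$. So every classical eigenfunctional of slope $<k+1$ extends uniquely to one in our sense.

**Theorem A.** Assume (H). Let $\lambda$ be an eigenfunctional with eigenvalue $\alpha$, and put $\kappa=p^{-1-m}/\alpha$. For every $g^*$-isotypic cusp form $h$ of level $M$,
$$\big\langle\log z,\ \eta_\lambda\otimes\omega_{(1-\kappa U)h}\big\rangle=(-1)^m\,m!\;\lambda\big(\Xi(h,x^{1+j})\big).$$
The operator $1-\kappa U$ is invertible on the space of such forms.

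### 2.5. Perrin-Riou's formula

Now let $\alpha$ be a root of $X^2-a_p(f)X+\varepsilon_f(p)p^{k+1}$ with
$$2v_p(\alpha)<k+1,$$
where $\varepsilon_f(p)=0$ if $p\mid N_f$. Let $f_\alpha$ be the corresponding normalised $U$-eigenform. In weight $w$ put $H|W_M=M^{-w/2}\tau^{-w}H(-1/M\tau)$. Write
$$\langle H_1,H_2\rangle_M=\int_{\Gamma_0(M)\backslash\mathfrak H}\overline{H_1}H_2\,y^k\,dx\,dy,\qquad\Omega=\langle f,f\rangle_{N_f}.$$
For smooth forms of moderate growth, weight $k+2$ and character $\varepsilon_f$, define
$$\lambda_\infty(H)=M^{k/2}\alpha^{-n}\,\Omega^{-1}\langle f_\alpha^*,H|W_M\rangle_M .$$
Extend it by zero on the other characters.

The adjoint of $U$ is its $W_M$-conjugate, so $\lambda_\infty U=\alpha\lambda_\infty$. The identity $\operatorname{Tr}^{Mp}_M(H|W_{Mp})=p^{-k/2}(UH)|W_M$ shows that $\lambda_\infty$ is independent of $n$.

On holomorphic forms $\lambda_\infty$ is defined over $\overline{\mathbf Q}$. It has two extensions to cohomology:

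* the $p$-adic eigenfunctional $\lambda$ given by Coleman's theorem;
* the complex functional $\eta_\infty$, which applies $\lambda_\infty$ to the component of Hodge type $(k+1,0)$ of a closed one-form. It is cup product with an antiholomorphic cusp form.

Let $g_\chi$ be the newform attached to $g\otimes\chi^{-1}$. Let $N_\chi$ be its level, $c=v_p(N_\chi)$, and $D=Np^c/N_\chi$. The integer $D$ is independent of $\chi$. Define $w_\chi$ and the polynomial $P_\chi$ by
$$g_\chi^*|W_{N_\chi}=N_\chi^{-1-k'/2}\,w_\chi\, g_\chi,\qquad P_\chi(X)^{-1}=\sum_{i\ge0}a_{p^i}(g_\chi^*)X^i.$$
Put $\kappa=p^{s-k'-2}/\alpha$, which agrees with Theorem A for $s=1+j$, and set
$$\mathfrak e(\chi,s)=\chi(-D)\,N^{s-k'-2}\,w_\chi\,\kappa^{c}P_\chi(\kappa),$$
$$L(f_\alpha,g_\chi,s)=L_{(Np)}(\varepsilon\chi^{-2},2s-k-k'-2)\sum_{i\ge1} a_i(f_\alpha)a_i(g_\chi)\,i^{-s},$$
$$\Lambda(\chi,s)=(2\pi i)^{k'-k}\pi^{k+1}(2\pi)^{-2s}\,\Gamma(s)\Gamma(s-k'-1)\,L(f_\alpha,g_\chi,s).$$
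The subscript $(Np)$ removes the Euler factors at primes dividing $Np$. At geometric $s$ the second gamma factor has a pole, so $\Lambda(\chi,s)$ is an explicit multiple of $L'(f_\alpha,g_\chi,s)$.

Take $n\ge c$, and put $h^\chi=g_\chi^*(M\tau/N_\chi)$. For geometric $s$, the two regulators of the class $z$ of $(f,g_\chi,j)$ are
$$R_p=\langle\log z,\eta_\lambda\otimes\omega_{h^\chi}\rangle,\qquad R_\infty=\eta_\infty\big((t_{\rm Fil}-\overline{t_{\rm Fil}})(\omega_{h^\chi}\otimes\omega_F)\big).$$
The second is Beilinson's regulator, computed in the Hodge realisation of $\mathbf E$.

**Theorem B.** There is an analytic function $L_p$ on the characters of $\mathbf Z_p^\times$, of growth $O(\log^\rho)$ for every $\rho>2v_p(\alpha)$, with the following values for every $\chi$.

1. If $s$ is critical, then $L_p(x^s\chi)=\mathfrak e(\chi,s)\,\Lambda(\chi,s)/\Omega$.
2. If $s=1+j$ is geometric and $(f,g_\chi,j)$ satisfies (H), then
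$$L_p(x^s\chi)=\chi(-D)\,\kappa^{c-n}P_\chi(\kappa)\,\frac{(-1)^m}{m!}\,R_p$$
and
$$L_p(x^s\chi)\,R_\infty=\mathfrak e(\chi,s)\,\frac{\Lambda(\chi,s)}{\Omega}\,R_p .$$

These values determine $L_p$ among functions of growth order $<k+1$. If $\alpha$ is a unit, $L_p$ is Hida's bounded $p$-adic $L$-function [Hi] in the present normalisation.

Thus the critical and non-critical formulas have the same local factor, as Perrin-Riou predicts. For $p\nmid N_fN_g$ and $\chi=1$, the factor $P_1(\kappa)L(f_\alpha,g,s)/L(f,g,s)$ is the four-term Euler factor of [KLZ1].

**Corollary C.** Suppose $\alpha$ is a unit and $k\ge k'+2$. For all but finitely many $\chi$, and all $0\le j\le k'$, we have $R_p\ne0$. In particular, the Rankin–Eisenstein class of $(f,g_\chi,j)$ has non-zero localisation at $p$.

## 3. Restriction to the Igusa curve

We use three results, each natural at the level of complexes.

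* **(HK1)** [Be], [DN]. For varieties over $\mathbf Q_p$, geometric Hyodo–Kato cohomology computes $D_{\rm pst}$ of étale cohomology. Its Hyodo–Kato isomorphism corresponds to the filtered de Rham comparison.
* **(HK2)** [CN1, §5], [CN2, Theorem 4.27]. Smooth dagger spaces over $\mathbf Q_p$ have a geometric Hyodo–Kato cohomology, with Frobenius and Galois actions. It is naturally isomorphic to de Rham cohomology over $\mathbf C_p$. For the generic fibre of a smooth weak formal scheme, it is functorially the rigid cohomology of the special fibre, with scalars extended.
* **(HK3)** [Sh, Theorem 1.4]. The first theory for $X$ agrees with the second for $X^{\rm an}$, compatibly with Frobenius, Galois action and the maps to de Rham cohomology.

**Lemma 2.** Let $\mathcal K$ be built from the cohomology complexes of finitely many smooth quasi-projective $\mathbf Z_p$-schemes, using rational combinations of pullbacks, direct summands and mapping fibres. Suppose their weak completions have Frobenius lifts $\mathrm{Fr}$ commuting with all the morphisms used.

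Let $\mathcal K_{\rm dR}$ and $\mathcal K_\dagger$ be the de Rham realisations over $\mathbf C_p$ on the algebraic and dagger generic fibres. Then $H^i(\mathcal K_{\text{ét}})$ is de Rham, and
$$\mathrm{res}:H^i(\mathcal K_{\rm dR})\to H^i(\mathcal K_\dagger)$$
is $\mathcal W$-equivariant. On the target, inertia acts trivially and geometric Frobenius acts by $\mathrm{Fr}^*$.

*Proof.* Natural maps of complexes pass to summands and fibres. By (HK1), the étale cohomology is de Rham and its Weil action is the one on Hyodo–Kato cohomology. By (HK3) and functoriality in (HK2), restriction is equivariant for the Hyodo–Kato actions.

By (HK2), the action on the target is unramified, and geometric Frobenius is induced by the absolute Frobenius of the special fibres over $\mathbf F_p$. This is the reduction of $\mathrm{Fr}$, so it acts on Hyodo–Kato cohomology as $\mathrm{Fr}^*$. The Hyodo–Kato isomorphism is natural for $\mathrm{Fr}$, so the same holds in de Rham cohomology. ∎

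Let $S\subset\mathcal Y$ be the canonical lift of a closed point of the special fibre. It is finite étale over $\mathbf Z_p$ and stable under $\mathrm{Fr}$.

For $w>0$ put $R\Gamma'(\mathcal V_w)=R\Gamma(\mathcal V_w)$. For $w=0$, let $R\Gamma'$ be the fibre of the map $R\Gamma(Y)\to\mathbf Q_p$ that restricts to $S$ and averages over $\operatorname{Gal}(S/\mathbf Z_p)$. On both $Y$ and $Z$, the only cohomology of $R\Gamma'(\mathcal V_w)$ is the usual $H^1$. Define
$$\mathcal K=\operatorname{fibre}\Big(R\Gamma'(\mathcal V_{k'})\otimes R\Gamma'(\mathcal V_r)\xrightarrow{[\ ,\ ]}R\Gamma(\mathcal V_k)(-m)\Big).$$

Lemma 2 applies to $\mathcal K$. Indeed, by Lieberman's trick [KLZ1, §3.2], $R\Gamma(\mathcal V_w)[-w]$ is a summand of the cohomology of the fibre power $E^w$ over $\mathcal Y$. The tensor product is realised on products by Künneth.

Up to sign, the bracket is pullback along the map $E^{k+m}\to E^{k'}\times E^r$ identifying $m$ pairs of coordinates, followed by projection to $\operatorname{Sym}^kH^1\otimes(H^2)^{\otimes m}$. The projectors use only permutations and the maps $[-1]$ and $[0]$. All these morphisms commute with the canonical Frobenius lifts, as do the natural Leray identifications with de Rham complexes with coefficients.

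In each realisation there is an exact sequence
$$0\to H^1(\mathcal V_k)(-m)\xrightarrow{\ \iota\ }H^2(\mathcal K)\to H^1(\mathcal V_{k'})\otimes H^1(\mathcal V_r)\to0.\tag{5}$$

**Lemma 3.** Pulling (5) back to $\mathbf B$ and pushing it out to $\mathbf A$ gives the class $z$, up to a conventional sign. The same holds in the Hodge realisation, with any base point in place of $S$.

*Proof.* The connecting morphism is a composite like (2), except that $\mathbb V_{g^*}[-1]$ and the Eisenstein line are lifted to $R\Gamma$ through $R\Gamma'$. Two lifts inducing the same map on $H^1$ differ by a map through $H^0$.

If $k'=0$, the resulting change factors through the projection of the Eisenstein line to $\mathbf A$, which is zero. If $r=0$, it factors through the projection of $\mathbb V_{g^*}$ to $\mathbf A$, which is zero by (H). In positive weights $H^0=0$. ∎

We fix the sign of $z$ so that it is the class of this extension.

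## 4. Proof of Theorem A

Write the differential of the mapping fibre as $d(x,y)=(dx,[x]-dy)$. One-forms $b,b'$ on $Z$ with values in $\mathcal V_{k'},\mathcal V_r$ define a class $\{b,b'\}=(b\otimes b',0)$ in $H^2(\mathcal K_\dagger)$. The boundaries of $(b\otimes\xi',0)$ and $(\xi\otimes b',0)$ give
$$\{b,\nabla\xi'\}=\iota[b,\xi'],\qquad\{\nabla\xi,b'\}=-\iota[\xi,b'].\tag{6}$$
Here primitives of weight $0$ must have average zero on $S$. Moreover,
$$\varphi\{b,b'\}=\{\varphi b,\varphi b'\},\qquad\varphi\iota=p^m\iota\varphi.$$

**Step 1: extending $\lambda$.** Put $\mu=p^{k+1+m}/\alpha$. This is the Frobenius eigenvalue of $\lambda$ on $H^1(Z,\mathcal V_k)(-m)$. Since $\eta_\lambda\ne0$, Lemma 2 shows that the unramified character with value $\mu$ is a quotient of $\mathbf A_{\rm dR}$. By (3) it does not occur in $\mathbf B_{\rm dR}$. So $\varphi-\mu$ is bijective on $\mathrm{res}(\mathbf B_{\rm dR})$.

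Let $\mathbf E_\dagger\subset H^2(\mathcal K_\dagger)$ be the preimage of $\mathrm{res}(\mathbf B_{\rm dR})$. It follows that $\lambda$ extends uniquely to a functional $\tilde\lambda$ on $\mathbf E_\dagger$ with $\tilde\lambda\varphi=\mu\tilde\lambda$.

Put $T(b,b')=\tilde\lambda\{b,b'\}$ whenever $\{b,b'\}\in\mathbf E_\dagger$. Since $k'+r=k+2m$,
$$T(Vb,Vb')=p^{-k'-r-2}\mu\,T(b,b')=\kappa\,T(b,b').\tag{7}$$

**Step 2: the regulator is $T$.** The functional $\tilde\lambda\circ\mathrm{res}$ restricts to $\eta_\lambda$ on $H^1_{\rm dR}(Y,\mathcal V_k)$, so it descends to $\mathbf E_{\rm dR}$. By Lemma 2 it transforms under $\mathcal W$ by the character $\mu$. Hence it kills $t_{\mathcal W}(\mathbf B_{\rm dR})$.

The algebraic cocycle $(\omega_h\otimes\omega_F,0)$ has logarithmic poles and lies in $\operatorname{Fil}^{k'+r+2}$. It therefore represents $t_{\rm Fil}(\omega_h\otimes\omega_F)$. Thus
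$$\langle\log z,\eta_\lambda\otimes\omega_h\rangle=T(\omega_h,\omega_F).\tag{8}$$

**Step 3: evaluating $T$.** Write $b=\omega_h$ and $b'=\omega_F$, so that $Ub'=b'$. By Lemma 1 there are depleted $\xi,\xi'$ with
$$b=\nabla\xi+VUb,\qquad b'=\nabla\xi'+Vb'.$$
Then
$$T(b,b')=T(b,\nabla\xi')+T(\nabla\xi,Vb')+T(VUb,Vb').$$
All three terms are defined. The first two symbols lie in the image of $\iota$, and the third is a multiple of $\varphi\{\omega_{Uh},\omega_F\}$. By (6) and (7),
$$T(b,b')=\lambda[b,\xi']-\lambda[\xi,Vb']+\kappa\,T(Ub,b').$$

Renormalising a primitive of weight $0$ does not affect this identity. It changes a term by a multiple of $\lambda(\omega_F)$ if $k'=0$, or of $\lambda(\omega_h)$ if $r=0$. These vanish because the Hecke eigenvalues of $F$ and $h$ differ from those of $f$.

The expansion of $\xi$ is depleted and that of $Vb'$ is a series in $q^p$. So $[\xi,Vb']$ is depleted, and $\lambda$ kills it. Finally, $(1-V)F=\theta^{m+1}\mathcal E_{x^{1+j}}$, so (4) gives
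$$[b,\xi']=(-1)^mm!\,\Xi(h,x^{1+j}).$$
Together with (8), this proves the formula.

For the last assertion, $p^{k+1}/\alpha$ is a Frobenius eigenvalue of $\mathbb V_f$, so $|\alpha|\ge p^{k/2}$ in $\mathbf C$. The eigenvalues of $U$ on $g^*$-isotypic forms have absolute value at most $p^{(k'+1)/2}$. Those of $\kappa U$ therefore have absolute value at most $p^{-(r+1)/2}<1$. ∎

## 5. Construction of the p-adic L-function

Fix $n$, and put $h_0=g^*(D\tau)$. Extend $x^{s-1}\chi\mapsto\Xi(h_0,x^s\chi)$ linearly to a map $\phi\mapsto\Xi_\phi$ on locally polynomial functions of degree $\le k$ on $\mathbf Z_p^\times$.

**Proposition 4.** Let $\rho>2v_p(\alpha)$. For $\phi=(x-b)^i\,1_{b+p^a\mathbf Z_p}$ with $b\in\mathbf Z_p^\times$ and $0\le i\le k$,
$$|\lambda(\Xi_\phi)|\le C_\rho\,p^{a(\rho-i)}.$$

*Proof.* We may assume $a\ge n$. The letter $C$ denotes constants independent of $a$, $b$ and $\chi$.

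For small rational $0\le v\le v_0$, let $X(v)$ be the neighbourhood of $Z$, with its cusp discs added, where the Hasse invariant has valuation ("height") at most $v$. For $v_0$ small, $X(v_0)\setminus X(0)$ is a disjoint union of annuli. Our primitives extend across the cusp discs, because the recursion $\nabla\xi=\omega_{\mathcal G}$ produces no negative powers of the parameter.

Let $\|\cdot\|_v$ be the supremum norm given by the integral structure of $\mathcal V_1$ and Kodaira–Spencer. We use four standard facts.

* **(i)** $\|\cdot\|_0$ is the supremum of the coefficients of the expansion, since the Igusa curve is irreducible.
* **(ii)** $\|y\|_{tv}\le\|y\|_0^{1-t}\|y\|_v^{t}$ for $0<t<1$, by the three circles theorem.
* **(iii)** $U$ takes sections on $X(v/p)$ to sections on $X(v)$, and $V$ does the reverse. These maps and $\nabla$ have norms bounded independently of $v$.
* **(iv)** $\lambda$ is bounded for $\|\cdot\|_v$ whenever $v>0$. Indeed $U$ is compact, so the image of $U-\alpha$ is closed and of finite codimension.

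*A sharp bound on $X(0)$.* The $l$-th component of $\Xi_\phi$ is
$$h_0\,\theta^{-l}\sum_{p\nmid dd'}\varepsilon(d)\,d^kd'^{\,-k'-1}\,\big(\gamma_l(1+x\partial_x)\phi\big)(d'/d)\,q^{dd'}.$$
The polynomial $\gamma_l$ has degree $2l$, so the coefficients have size at most $Cp^{-a(i-2l)}$. By (1), $U^{2a}$ multiplies this component by $p^{2al}$. Hence
$$\|U^{2a}\Xi_\phi\|_0\le Cp^{-ai}.\tag{9}$$

*A crude bound on a fixed neighbourhood.* Let $\chi$ be defined modulo $p^a$, and put $v=v_0p^{-2a}$. We claim that
$$\|\Xi(h_0,x^s\chi)\|_{v/2}\le C^a.\tag{10}$$

The form $\mathcal G$ of Lemma 1 has level $Np^{2a}$. By finite Fourier inversion it is a combination of the standard Eisenstein series of level $Np^a$, evaluated at $Np^a\tau$. The coefficients of this combination, and the expansions of these series at all cusps, have denominators $p^{O(a)}$. By the $q$-expansion principle, $\mathcal G$ has norm at most $C^a$ on its whole modular curve. The canonical subgroup of order $p^{2a}$ exists on $X(v)$, so $\|\mathcal G\|_v\le C^a$.

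For critical $s$, (10) now follows from (iii). For geometric $s$, by (4), we must bound the depleted primitive $\xi$ of $\omega_{\mathcal G}$.

On each annulus, $\mathcal V_r$ has a horizontal basis pulled back from a supersingular disc of level $N$. By the logarithmic growth theorem [DR], this basis and its dual have norm $O(y^{-r})$ at height $y$. Expand $\omega_{\mathcal G}$ in this basis. The residues vanish, since the form is exact near $Z$. So termwise integration gives a primitive $\xi_1$ on the annuli.

Estimate the Laurent coefficients at heights $v/4$ and $v$. At height $v/2$, division by the exponents then costs at most a factor
$$\max_{\nu\ge1}\nu\,p^{-\nu v/C}=O(1/v).$$
Thus $\xi_1$ has norm at most $C^a$ at height $v/2$.

The operator $V$ is injective, hence bijective, on the finite-dimensional space of horizontal sections on the annuli. So $1-VU$ kills $\xi-\xi_1$, and $\xi=(1-VU)\xi_1$ there. The operator $VU$ preserves heights and is bounded on each height. Hence $\xi$ extends to height $v/2$ with norm at most $C^a$. Also $\|\xi\|_0\le C$ by (i). The maximum principle proves (10).

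The function $\phi$ is a combination of the $x^{s-1}\chi$ with coefficients of size at most $C^a$. So (10) and (iii) give
$$\|U^{2a}\Xi_\phi\|_{v_0/2}\le C^a.\tag{11}$$

*Conclusion.* We have $\lambda(\Xi_\phi)=\alpha^{-2a}\lambda(U^{2a}\Xi_\phi)$. Apply (iv) on $X(tv_0/2)$, and then (ii), (9) and (11):
$$|\lambda(\Xi_\phi)|\le C_t\,p^{2av_p(\alpha)}\,p^{-ai(1-t)}\,C^{at}.$$
Taking $t$ small proves the proposition. ∎

By Amice–Vélu and Vishik [AV], [Vi], a functional satisfying this bound for some $\rho<k+1$ extends uniquely to a distribution of order $\rho$. Define $L_p(\sigma)$ to be the integral of $x^{-1}\sigma(x)$ against it. Then $L_p$ has the growth stated in Theorem B, and
$$L_p(x^s\chi)=\lambda\big(\Xi(h_0,x^s\chi)\big)\qquad(1\le s\le k+1).\tag{12}$$

Suppose $\alpha$ is a unit. By [Co] we can write $\Xi(h_0,\sigma)=\omega_H+\nabla y$, with $H$ an overconvergent form. Comparing leading coefficients gives $h_0\mathcal E_\sigma=H+\theta y_0$. Hida's projector $e_{\rm ord}$ kills the image of $\theta$, so (12) equals $\lambda(e_{\rm ord}(h_0\mathcal E_\sigma))$. These are the values of Hida's bounded measure. By uniqueness, that measure gives $L_p$.

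## 6. The complex calculation

Fix $\chi$, take $n\ge c$, and put $\psi=\varepsilon\chi^{-2}$ modulo $M$. In this section $F$ refers to the pair $(f,g_\chi)$, and $\Xi^\chi$ denotes the kernel of §2.3 for that pair. Define, by analytic continuation in $\nu$,
$$G_{w,\nu}(\tau)=\frac{\Gamma(w+\nu)}{2(-2\pi i)^w\pi^\nu}\sum_{(a,b)\ne(0,0)}\frac{\psi(a)\,y^\nu}{(a\tau+b)^w|a\tau+b|^{2\nu}}.$$
Directly from the sum,
$$\delta G_{w,\nu}=G_{w+2,\nu-1},\qquad UG_{w,\nu}=p^{w+\nu-1}G_{w,\nu}.$$
For integers $1-w\le\nu\le0$, the standard Fourier expansion shows that $G_{w,\nu}$ is nearly holomorphic, with holomorphic part
$$\text{const}+\sum_{d,d'\ge1}\psi(d)\,d^{-\nu}d'^{\,w+\nu-1}q^{dd'}.$$
In particular $G_{r+2,-r-1}=F$. Put $G_s=G_{k-k',\,s-k-1}$.

**Lemma 5.** $\lambda_\infty(h^\chi G_s)=\kappa^nN^{s-k'-2}\,w_\chi\,\Lambda(\chi,s)/\Omega$.

*Proof.* We have $h^\chi|W_M=M^{-1-k'/2}w_\chi g_\chi$. Put $w=k-k'$ and $\nu=s-k-1$. Substituting $-1/M\tau$ and extracting $\gcd(a,b)$ gives
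$$G_s|W_M=M^{\nu+w/2}\,\frac{\Gamma(w+\nu)}{(2\pi i)^w\pi^\nu}\,L_{(Np)}(\psi,w+2\nu)\sum_{\pm(a,b)}\frac{\psi(b)\,y^\nu}{(a\tau+b)^w|a\tau+b|^{2\nu}}.$$
The last sum runs over coprime pairs with $M\mid a$, up to sign. Unfolding it against $\overline{f_\alpha^*}\,g_\chi$, for large $\operatorname{Re}s$, gives
$$\Gamma(s)(4\pi)^{-s}\sum_i a_i(f_\alpha)a_i(g_\chi)\,i^{-s}.$$
The total power of $M$ is $s-k'-2$, and $M^{s-k'-2}\alpha^{-n}=\kappa^nN^{s-k'-2}$. Analytic continuation finishes the proof. ∎

**Lemma 6.** If $s$ is critical and $h$ is $g_\chi^*$-isotypic of level $M$, then
$$\lambda_\infty\big(((1-\kappa U)h)\,G_s\big)=\lambda\big(\Xi^\chi(h,x^s)\big).$$

*Proof.* The depletion of $G_s$ is $G_s^{[p]}=G_s-p^{s-k'-2}VG_s$. Since $U(h\cdot VG_s)=(Uh)G_s$, the left side equals $\lambda_\infty(hG_s^{[p]})$.

The algebraic section attached to $hG_s^{[p]}$ is $\Xi^\chi(h,x^s)$. It is cohomologous to $\omega_H$, where $H$ is the holomorphic projection of $hG_s^{[p]}$. Both sides therefore equal $\lambda_\infty(H)=\lambda(\omega_H)$. ∎

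**Lemma 7.** If $s$ is geometric and (H) holds, then $R_\infty=(-1)^mm!\,\lambda_\infty(h^\chi G_s)$.

*Proof.* This is Beilinson's calculation, as in [KLZ1, §6.2], carried out in our normalisation. Let $u_\infty$ be the multiple of $\bar\omega$ with $\langle\omega,u_\infty\rangle=1$, and put
$$\xi_\infty=\sum_{i=0}^r(-1)^i\frac{r!}{(r-i)!}\,G_{r-2i,\,i-r}\;\omega^{r-i}u_\infty^i.$$
By [KLZ1, 4.4.5], transported by $W_M$, the form $b^-=\omega_F-\nabla\xi_\infty$ is antiholomorphic, of type $(0,r+1)$.

Compute $\mathcal K$ using smooth forms with logarithmic singularities. These compute the Hodge filtration and its conjugate, and the differential is strict for both [Bu]. The two-form $[\omega_{h^\chi}\wedge b^-]$ is exact, since $Y$ is affine. It therefore has a primitive $\beta\in\overline{\operatorname{Fil}}{}^{\,k+1-j}$.

The cocycle $(\omega_{h^\chi}\otimes b^-,\beta)$ is a lift of $\omega_{h^\chi}\otimes\omega_F$ in $\overline{\operatorname{Fil}}{}^{\,r+1}$. It differs from the lift given by $\overline{t_{\rm Fil}}$ by an element of $\overline{\operatorname{Fil}}{}^{\,k+1-j}H^1(\mathcal V_k)$, which $\eta_\infty$ kills. By (6),
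$$R_\infty=\eta_\infty\big([\omega_{h^\chi},\xi_\infty]-\beta\big).$$
For $r=0$, the constant in $\xi_\infty$ is irrelevant by (H).

Since $k+1-j\ge1$, the form $\beta$ has no component of type $(k+1,0)$. By the calculation giving (4), that component of $[\omega_{h^\chi},\xi_\infty]$ is $(-1)^mm!\,h^\chi G_s$. ∎

## 7. Proof of Theorem B and Corollary C

Put $h_1=g_\chi^*(D\tau)$, so that $h^\chi=V^{n-c}h_1$. For large $a$, the coefficients of $U^a\Xi(h_0,x^s\chi)$ involve only pairs of exponents $i,i'$ prime to $p$ with $i+i'\equiv0\pmod{p^a}$. For these pairs $\chi(i')=\chi(-i)$. So the twist by $\chi$ can be moved from the Eisenstein series to $h_0$, and (12) becomes
$$L_p(x^s\chi)=\chi(-D)\,\lambda\big(\Xi^\chi(h_1,x^s)\big).\tag{13}$$

On $g_\chi^*$-isotypic forms of level $M$, define
$$T_s(h)=\begin{cases}\lambda_\infty(hG_s),&s\text{ critical},\\[2pt] \dfrac{(-1)^m}{m!}\langle\log z,\eta_\lambda\otimes\omega_h\rangle,&s\text{ geometric}.\end{cases}$$
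By Lemma 6 and Theorem A, in both cases
$$T_s\big((1-\kappa U)h\big)=\lambda\big(\Xi^\chi(h,x^s)\big).\tag{14}$$
The right side depends only on the depletion of $h$, because $\lambda$ kills depleted sections.

Consider $Q(X)=P_\chi(X)\sum_{i\ge0}X^iU^ih^\chi$. By the Hecke recursion at $p$ this is a polynomial in $X$. It satisfies $(1-XU)Q(X)=P_\chi(X)h^\chi$, and it has the same depletion as $X^{n-c}h_1$. Apply (14) to $Q(\kappa)$ and use (13):
$$L_p(x^s\chi)=\chi(-D)\,\kappa^{c-n}P_\chi(\kappa)\,T_s(h^\chi).\tag{15}$$

For critical $s$, Lemma 5 turns (15) into part 1 of Theorem B. For geometric $s$, (15) is the first formula of part 2. Multiplying it by $R_\infty$ and using Lemmas 7 and 5 gives the second.

Hypothesis (H) fails for only finitely many $(\chi,j)$. Take the difference of two functions of order $<k+1$ with the stated values. Multiply it by an element of the Iwasawa algebra that is not a zero divisor and vanishes at the excluded points. The product vanishes at every $x^s\chi$ with $1\le s\le k+1$, so it is zero by [AV], [Vi]. This proves uniqueness and completes the proof of Theorem B. ∎

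*Proof of Corollary C.* Since $k\ge k'+2$, the point $s=k+1$ is critical and lies on or to the right of the edge of the critical strip. The automorphic Rankin–Selberg $L$-function does not vanish there [Shd].

For sufficiently ramified $\chi$, all Euler factors at $p$, including $P_\chi$, equal $1$. At a prime $\ell\mid N$, our Dirichlet series differs from the automorphic one by a fixed non-zero rational function of $\chi(\ell)^{-1}\ell^{-s}$. Moreover, $\chi(\ell)$ takes any given value for only finitely many $\chi$.

Thus $L_p(x^{k+1}\chi)\ne0$ for almost all $\chi$, and $L_p$ is non-zero on every component of the character space. Being bounded, it has finitely many zeros by Weierstrass preparation. Hypothesis (H) is automatic since $k\neq k'$. The first formula of Theorem B(2) now gives $R_p\ne0$ for almost all $\chi$. ∎

## References

* [AV] Y. Amice, J. Vélu, *Distributions p-adiques associées aux séries de Hecke*, Astérisque 24–25 (1975).
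* [BDR] M. Bertolini, H. Darmon, V. Rotger, *Beilinson–Flach elements and Euler systems I, II*, J. Algebraic Geom. 24 (2015).
* [Be] A. Beilinson, *On the crystalline period map*, Camb. J. Math. 1 (2013).
* [BH] D. Benois, S. Horte, *On extra zeros of p-adic Rankin–Selberg L-functions*, arXiv:2009.01096.
* [BS] A. Burungale, M. Sangiovanni Vincentelli, *Theta classes on modular curves and Euler systems II*, arXiv:2612.04472.
* [Bu] J. I. Burgos, *A $C^\infty$ logarithmic Dolbeault complex*, Compositio Math. 92 (1994).
* [CN1] P. Colmez, W. Nizioł, *On p-adic comparison theorems for rigid analytic varieties, I*, arXiv:1905.04721.
* [CN2] P. Colmez, W. Nizioł, *On the cohomology of p-adic analytic spaces, I*, arXiv:2104.13448.
* [Co] R. Coleman, *Classical and overconvergent modular forms*, Invent. Math. 124 (1996); *Classical and overconvergent modular forms of higher level*, J. Théor. Nombres Bordeaux 9 (1997).
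* [DN] F. Déglise, W. Nizioł, *On p-adic absolute Hodge cohomology and syntomic coefficients, I*, Comment. Math. Helv. 93 (2018).
* [DR] B. Dwork, P. Robba, *Effective p-adic bounds for solutions of homogeneous linear differential equations*, Trans. Amer. Math. Soc. 259 (1980).
* [Hi] H. Hida, *A p-adic measure attached to the zeta functions associated with two elliptic modular forms, I*, Invent. Math. 79 (1985).
* [HKM] T.-H. Huang, A. Kazi, L. Marannino, *New perspectives on p-adic regulator formulae*, arXiv:2601.05406.
* [KLZ1] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes for modular forms*, arXiv:1501.03289.
* [KLZ2] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes and explicit reciprocity laws*, arXiv:1503.02888.
* [Lo] D. Loeffler, *A note on p-adic Rankin–Selberg L-functions*, arXiv:1704.04049.
* [LZ] D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes in Coleman families*, arXiv:1506.06703.
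* [Ma] L. Marannino, *Explicit reciprocity laws for diagonal classes: higher level cases*, arXiv:2402.13648.
* [Sa] T. Saito, *Modular forms and p-adic Hodge theory*, Invent. Math. 129 (1997).
* [Sh] X. Shao, *Hyodo–Kato cohomology in rigid geometry: some foundational results*, arXiv:2502.13315.
* [Shd] F. Shahidi, *On certain L-functions*, Amer. J. Math. 103 (1981).
* [Vi] M. Vishik, *Non-archimedean measures connected with Dirichlet series*, Mat. Sb. 99 (1976).
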